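\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\title{Schrijver's rainbow path conjecture for graphs of large minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schrijver conjectured that every properly edge-coloured $d$-regular graph contains a rainbow path with $d-1$ edges. This is a graph-theoretic counterpart of Graham's rearrangement conjecture, and it contains Andersen's conjecture on complete graphs. We prove it for all sufficiently large $d$. In fact we show that minimum degree $d$ is enough, with no restriction on the maximum degree or the number of colours. The bound $d-1$ is best possible.

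The main new idea is to follow the expected length of a longest rainbow path inside growing random sets of vertices and colours. This gives the exact answer unless the graph contains a nearly complete subgraph on about $d$ vertices, and we treat that case by absorption.
\end{abstract}

\section{Introduction}

An edge colouring is \emph{proper} if each colour class is a matching, and a subgraph is \emph{rainbow} if no colour appears on it twice. A greedy argument finds a path of length $d$ in any graph of minimum degree $d$. The following conjecture \cite{Sch} predicts that, for regular graphs, asking for a rainbow path costs only one edge.

\begin{conj}[Schrijver]\label{conj}
Every properly edge-coloured $d$-regular graph contains a rainbow path of length $d-1$.
\end{conj}

The conjecture is stated in \cite{BFMPY} for colourings with exactly $d$ colours, and in \cite{Wil} in the form above. The loss of one edge is necessary for every $d\ge3$, by an example going back to Maamoun and Meyniel \cite{MM}. Take the Cayley graph of $\mathbb F_2^{d-1}$ generated by a basis together with its sum, and colour each edge by its generator. Every walk that uses each of the $d$ colours once is closed.

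Two special cases have received much attention. For complete graphs, Conjecture~\ref{conj} is Andersen's conjecture \cite{And} from 1989. Alon, Pokrovskiy and Sudakov \cite{APS} proved it asymptotically. Bowtell, Montgomery, M\"uyesser and Pokrovskiy \cite{BMMP} recently proved it for large complete graphs, using Montgomery's work \cite{M23} on the Ryser--Brualdi--Stein conjecture. For Cayley graphs generated by involutions, Conjecture~\ref{conj} asks for an ordering of the generators with distinct partial products, which is a form of Graham's rearrangement problem \cite{Gra}. Following work of Bedert, Buci\'c, Kravitz, Montgomery and M\"uyesser \cite{BBKMM} and of Pham and Sauermann \cite{PS}, that problem was solved for large subsets of all finite groups by Kuang and Wang \cite{KW}.

For general regular graphs, Buci\'c, Frederickson, M\"uyesser, Pokrovskiy and Yepremyan \cite{BFMPY} found rainbow paths of length $(1-o(1))d$, and Wilson \cite{Wil} extended this to regular digraphs. Under a minimum degree condition alone, the best published bound we know of is about $2d/3$, due to Chen and Li (see \cite{BCR}) and to Johnston, Palmer and Sarkar \cite{JPS}. A conjecture of Chen and Li \cite{CL} implies that the answer is again $d-1$, and \cite{BFMPY} asks whether one can at least reach $d-o(d)$. We determine the exact answer for large $d$.

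\begin{theorem}\label{thm:main}
There is $d_0$ such that, for all $d\ge d_0$, every properly edge-coloured graph with minimum degree at least $d$ contains a rainbow path of length $d-1$.
\end{theorem}

In particular, Conjecture~\ref{conj} holds for large $d$, as does the Chen--Li conjecture for proper colourings. The proof does not rely on the special cases above, so it also gives a new proof of Andersen's conjecture for large complete graphs.

Call a properly edge-coloured graph \emph{$d$-reduced} if its minimum degree is at least $d$ and every edge has an end of degree exactly $d$. By deleting edges, it suffices to prove Theorem~\ref{thm:main} for such graphs. A nonempty set $U\subseteq V(G)$ is an \emph{$\eps$-cluster} if $|U|\le(1+\eps)d$, every vertex of $U$ has at least $(1-\eps)d$ neighbours in $U$, and at least half of them have at least $d-d^{1/5}$ neighbours in $U$. Theorem~\ref{thm:main} follows at once from the next two statements.

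\begin{prop}\label{prop:none}
For every $\eps>0$ and all sufficiently large $d$, every $d$-reduced graph with no $\eps$-cluster contains a rainbow path of length $d-1$.
\end{prop}

\begin{prop}\label{prop:cluster}
There is $\eps>0$ such that, for all sufficiently large $d$, every $d$-reduced graph with an $\eps$-cluster contains a rainbow path of length $d-1$.
\end{prop}

To prove Proposition~\ref{prop:none}, split the vertices and the colours into random halves. Rainbow paths from a vertex $u$ into the two halves can be joined at $u$. So it is enough to find $u$ for which the longest such path into one half has expected length greater than $d/2-1$. We let the density $t$ of the colours grow to $1/2$ while the set of vertices grows alongside it. We show that the expected length, averaged over $u$, grows at rate at least $d-o(1)$, and that less than one edge is lost at the start.

Our basic inequality has two antecedents. For colours alone it is a form of the Graham--Kleitman theorem on increasing trails \cite{GK}. For vertices alone it is close to the exchange of roots in the recent proof of the Erd\H os--S\'os conjecture by GPT-6 Astra (see \cite{RS,Wood}). The work here lies in controlling the interaction between the two.

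\textbf{Organisation.} Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:none} proves Proposition~\ref{prop:none}. Section~\ref{sec:dense} finds rainbow Hamilton paths in nearly complete graphs, and Section~\ref{sec:cluster} uses them to prove Proposition~\ref{prop:cluster}. Section~\ref{sec:conc} discusses the limits of the method.

\section{Notation and preliminaries}\label{sec:prelim}

\textbf{Notation.} Graphs are finite and simple, and the length of a path is its number of edges. An \emph{arc} is an ordered pair of adjacent vertices. We write $C(H)$ for the set of colours on $H$. A \emph{path forest} is a vertex-disjoint union of paths, which may be single vertices. A \emph{$q$-random} subset contains each element independently with probability $q$. We write $\alpha\ll\beta$ if $\alpha$ is sufficiently small in terms of $\beta$. Implied constants are absolute, except that in Section~\ref{sec:none} they may depend on the constant $\eta$.

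\begin{lemma}[McDiarmid's and Chernoff's inequalities]
Let $Z$ be a function of independent random variables, and let $x>0$. If changing the $i$th variable changes $Z$ by at most $b_i$, then $\Prb(|Z-\E Z|\ge x)\le2\exp(-2x^2/\sum b_i^2)$. If $Z$ is a sum of independent variables with values in $[0,b]$, then $\Prb(|Z-\E Z|\ge x)\le2\exp(-x^2/(2b\,\E Z+bx))$.
\end{lemma}

We use a special case of a theorem of Molloy and Reed, and a lemma of Montgomery.

\begin{theorem}[\cite{MR}]\label{thm:MR}
For large $\Delta$, the edges of any linear $3$-uniform hypergraph with maximum degree at most $\Delta$ can be partitioned into at most $\Delta+\Delta^{3/4}$ matchings.
\end{theorem}

\begin{lemma}[\cite{M19}]\label{lem:template}
For large $m$ there is a bipartite graph with maximum degree at most $100$ and classes $X$ and $Y\sqcup Z$, where $|X|=3m$ and $|Y|=|Z|=2m$, which has a perfect matching between $X$ and $Y\cup Z'$ for every $Z'\subseteq Z$ of size $m$.
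\end{lemma}

We end with two elementary lemmas. The induction in the first is standard for rainbow matchings (compare \cite{DFL}). The second uses a familiar second moment calculation on the cube (compare \cite{FP}).

\begin{lemma}\label{lem:matching}
A properly edge-coloured graph with at least $20j$ vertices of degree at least $j$ has a rainbow matching of size $j$.
\end{lemma}
\begin{proof}
If some vertex has degree at least $3j$, or some colour has at least $2j$ edges, delete that vertex or colour. Find a rainbow matching of size $j-1$ by induction and extend it by a deleted edge. Otherwise each edge shares a vertex or colour with fewer than $8j$ edges. There are at least $10j^2$ edges, so a greedy choice works.
\end{proof}

\begin{lemma}\label{lem:cube}
Fix $q\in(0,1)$. Declare $\emptyset$ open, and every other subset of $[N]$ open independently with probability $q$. There is a search with at most $2N^2$ queries, each about a new set obtained by adding one element to a set known to be open, such that the largest open set found has expected size $N-1+q-o(1)$ as $N\to\infty$.
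\end{lemma}
\begin{proof}
Let $k=\lfloor\log_2N\rfloor$. While the current set misses more than $k$ elements, query all its one-element extensions and move to an open one, stopping if there is none. On reaching a set $B$ that misses $k$ elements, explore everything reachable from $B$. Let $N-Y$ be the size of the largest open set found. The greedy rule alone gives $\Prb(Y\ge r)\le\sum_{s\ge r}(1-q)^s$. Also $\Prb(Y=0)=q\,\Prb(Y\le1)$. It therefore suffices to show that $\Prb(Y\ge2)=o(1)$.

We reach a set $B$ with probability $1-o(1)$. Let $Z$ count the maximal chains from $B$ to $[N]$ whose $k-1$ interior sets are open. If $K$ is the number of interior sets shared by two random chains, then
\[
\frac{\E Z^2}{(\E Z)^2}=\E q^{-K}\le1+\sum_{j=1}^{k-1}q^{-j}\sum_{\substack{n_0+\dots+n_j=k\\ n_i\ge1}}\frac{n_0!\cdots n_j!}{k!}.
\]
Iterating the inequality $\sum_{a=1}^{m-1}a!(m-a)!\le4(m-1)!$ bounds the inner sum by $4^j(k-j)!/k!\le4^j/(k(j-1)!)$. Hence the ratio is $1+o(1)$, and $\Prb(Z=0)=o(1)$.
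\end{proof}

\section{Long rainbow paths in graphs without clusters}\label{sec:none}

In this section we prove Proposition~\ref{prop:none}. Let $1/d\ll\eta\ll\eps$, and let $G$ be $d$-reduced with no $\eps$-cluster. Suppose for a contradiction that $G$ has no rainbow path of length $d-1$.

\subsection{Growing random sets}

We first make the degrees comparable. Call a vertex \emph{high} if its degree exceeds $(1+\eta)d$, and \emph{low} otherwise. Split each vertex of degree greater than $3d$ into copies with degrees in $((1+\eta)d,3d]$, sharing its edges among them. Call the resulting graph $G'$, and call its $n$ vertices \emph{nodes}. We use $G'$ only for averaging; all our paths are paths of $G$.

For a node $u$, let $\bar u$ be the corresponding vertex of $G$, and let $C(u)$ be the set of colours at $u$ in $G'$. The neighbours of a node correspond to distinct vertices. For a vertex $y$, let $N_y$ be the set of nodes adjacent to a copy of $y$, and for $u\in N_y$ let $c(y,u)$ be the colour of $y\bar u$. Then $|N_y|=\deg_G(y)$, and each node lies in at most $3d$ of the sets $N_y$.

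Give an arc $e$ of $G'$ weight $\varphi_e=1-\eta/4$ if it has a high end, and $\varphi_e=1$ otherwise. A high node satisfies $\frac\eta2\deg u\le\frac34(\deg u-d)$, so
\begin{equation}\label{eq:weights}
\sum_e\varphi_e\ge dn+D/4,\qquad\text{where }D=\sum_u(\deg u-d).
\end{equation}

Put $\Lambda=\log^{10}d$ and $t_0=\Lambda/d$. For $t\in[t_0,1/2]$ define
\[
\lambda(t)=\frac{\log^5d}{t^2d}+\one[t<1/\log d],\qquad p(t)=\frac\eta{100}+\Big(1-\frac\eta8\Big)t+\int_{t_0}^t\lambda(s)\,ds.
\]
The integral is $o(1)$. We perturb the vertex densities slightly, for use in the proof of Lemma~\ref{lem:key}. Take independent standard Gaussians $g_w$, one for each node. Set
\[
\theta_y=\frac1{\sqrt d\log^2d}\sum_{w\in N_y}g_w\quad\text{for low }y,\qquad\theta_y=0\quad\text{for high }y.
\]
Let $\psi(x)$ be the point of $[-\eta^2,\eta^2]$ closest to $x$, and let $p_y=p(t)+\psi(\theta_y)$. Note that $\eta/200\le p_y\le1/2$. Given $g$, let $X$ contain each vertex $y$ independently with probability $p_y$. Let $W$ be an independent $t$-random set of colours.

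Let $L_u=L_u(X,W)$ be the greatest length of a rainbow path in $G$ that ends at $\bar u$, has all its other vertices in $X$, and has all its colours in $W$. Write $\ell_u(t)=\E L_u$. Joining two paths at $\bar u$ gives $L_u(X,W)+L_u(X^c,W^c)\le d-2$. Since $L_u$ is increasing, comparison with $\frac12$-random sets gives
\begin{equation}\label{eq:end}
\ell_u(1/2)\le d/2-1.
\end{equation}
For a vertex or colour $i$, let $\nabla_iF$ be the value of $F$ with $i$ included minus its value with $i$ excluded. Put $I_i(u)=\E\nabla_iL_u\ge0$. Then
\begin{equation}\label{eq:deriv}
\ell_u'(t)=\sum_cI_c(u)+p'(t)\sum_yI_y(u).
\end{equation}

For an arc $e=(u,v)$ of colour $c$, put
\[
L_e^-=L_u(X-\bar v,W-c),\qquad L_e^+=L_v(X+\bar u,W+c),\qquad\sigma_e=L_e^+-L_e^--1.
\]
A path counted by $L_e^-$ can be extended along $e$, so $\sigma_e\ge0$. None of these three variables depends on whether $\bar u$, $\bar v$ or $c$ is included. Changing first the colour and then the vertex, we obtain
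\begin{equation}\label{eq:arc}
1+\E\sigma_e=\ell_v-\ell_u+(1-t)I_c(v)+tI_c(u)+\alpha_e+\beta_e,
\end{equation}
where
\[
\alpha_e=\E\big[(1-p_{\bar u})\nabla_{\bar u}L_v(X,W+c)\big]\ge0,\qquad\beta_e=\E\big[p_{\bar v}\nabla_{\bar v}L_u(X,W-c)\big]\ge0.
\]
We will need the following nonnegative functions of $t$:
\[
S=\sum_e\E\sigma_e,\qquad I=\sum_{u}\sum_yI_y(u),\qquad A=\sum_u\sum_{c\notin C(u)}I_c(u),\qquad R=D+S+A+(1+\lambda)I.
\]
The main estimate says that the growth of $X$ pays for the terms $\alpha_e$ and $\beta_e$.

\begin{lemma}\label{lem:key}
Uniformly in $t$, we have $\sum_e\varphi_e(\alpha_e+\beta_e)\le(1-\eta/5+\lambda/2)I+o(S+n)$.
\end{lemma}

Multiply \eqref{eq:arc} by $\varphi_e$ and sum over all arcs. The terms $\ell_v-\ell_u$ cancel, and the colour terms add up to at most $\sum_u\sum_cI_c(u)-A$. By \eqref{eq:weights}, \eqref{eq:deriv} and Lemma~\ref{lem:key}, we get $\sum_u\ell_u'\ge dn+\eta R/20-o(n)$. Integrating and using \eqref{eq:end},
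\begin{equation}\label{eq:budget}
\sum_u\ell_u(t_0)+\frac\eta{20}\int_{t_0}^{1/2}R\,dt\le(\Lambda-1+o(1))n.
\end{equation}
After proving Lemma~\ref{lem:key}, we will show that the first term alone is too large for this to hold.

\subsection{The cost of the vertices}

Call an event \emph{very likely} if its probability is $1-d^{-\omega(1)}$. The variables estimated below are bounded by $d^{O(1)}$, up to a Gaussian factor, and their coefficients have total absolute value at most $d^{O(1)}n$. Restricting each term to a very likely event therefore changes the whole sum by at most $d^{-\omega(1)}n$. We omit these errors from the notation.

For an arc $e=(u,v)$ of colour $c$, let
\[
\xi_e^-=\frac{\one[\bar v\notin X,\ c\notin W]}{(1-p_{\bar v})(1-t)},\qquad\xi_e^+=\frac{\one[\bar u\in X,\ c\in W]}{p_{\bar u}\,t}.
\]
Given $g$, these have mean $1$. Moreover, the $\xi_e^-$ on the arcs leaving a node are independent given $g$, as are the $\xi_e^+$ on the arcs entering it. If $i\notin\{\bar u,\bar v,c\}$ and $\kappa$ is determined by $W-c$, then
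\begin{equation}\label{eq:cond}
\E[\kappa\nabla_iL_e^-]=\E[\kappa\,\xi_e^-\nabla_iL_u],\qquad\E[\kappa\nabla_iL_e^+]=\E[\kappa\,\xi_e^+\nabla_iL_v].
\end{equation}
Next, suppose the numbers $a_y$ are determined by $W$ and that very likely $\sum a_y^2\le B^2$. As $\sigma_e\ge0$, McDiarmid's inequality (given $g$ and $W$) yields
\begin{equation}\label{eq:slack}
\Big|\E\sum_ya_y\nabla_y\sigma_e\Big|=\Big|\E\Big[\sigma_e\sum_ya_y\frac{\one[y\in X]-p_y}{p_y(1-p_y)}\Big]\Big|\le B\log d\cdot\E\sigma_e.
\end{equation}
When $t\ge1/8$, the same bound holds for sums over colours with deterministic coefficients. Together, these facts let us move influences from a node to its neighbours.

\begin{lemma}\label{lem:smooth}
Let $\omega_y(u)\in[0,1]$ be numbers such that every node $u$ has $\omega_{\bar u}(u)=0$, $\sum_y\omega_y(u)\le d^{O(1)}$ and $\sum_y\omega_y(u)^2=O(d)$. Put $\hat\omega_y(v)=\sum_{u\sim v}\omega_y(u)/\deg u$. Either let $\kappa_y(u)=1$ throughout, or suppose that each $\omega_y$ is supported on $N_y$ and let $\kappa_y(u)=\one[c(y,u)\in W]/t$. Then
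\[
\sum_{y,u}\omega_y(u)\,\E[\kappa_y(u)\nabla_yL_u]=(1+o(1))\sum_{y,v}\hat\omega_y(v)I_y(v)+O\Big(\frac{\log^3d}{t^2d}\,I+\frac{\log d}{\sqrt{td}}\,S\Big).
\]
\end{lemma}
\begin{proof}
Fix $u$ and $y\ne\bar u$. The sum of $\xi_e^-$ over the arcs $e=(u,v)$ with $\bar v\ne y$ is very likely $(1+o(1))\deg u$. None of these arcs has colour $c(y,u)$, and an arc with $\bar v=y$ has $\nabla_yL_e^-=0$. Since $\nabla_yL_u\ge0$, \eqref{eq:cond} shows that the left-hand side of the lemma equals
\[
(1+o(1))\sum_{e=(u,v)}\sum_y\frac{\omega_y(u)}{\deg u}\,\E\big[\kappa_y(u)(\nabla_yL_e^+-\nabla_y\sigma_e)\big].
\]
Very likely $|C(u)\cap W|\le6td$, and then $\sum_y(\omega_y(u)\kappa_y(u)/\deg u)^2=O(1/(td))$. By \eqref{eq:slack}, the terms with $\sigma_e$ contribute $O(S\log d/\sqrt{td})$.

By \eqref{eq:cond}, the other terms add up to $\sum_{\bar v\ne y}\E[Z_{y,v}\nabla_yL_v]$, where
\[
Z_{y,v}=\sum_{u\sim v}\frac{\omega_y(u)\,\kappa_y(u)\,\xi^+_{(u,v)}}{\deg u}.
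\]
Given $g$, this has mean $\hat\omega_y(v)$, and each summand is $O(1/(t^2d))$. Different summands involve different vertices $\bar u$. Each involves at most two colours, and by properness each colour occurs in at most two summands. Hence the summands split into three independent families. By Chernoff's inequality, very likely $|Z_{y,v}-\hat\omega_y(v)|\le\hat\omega_y(v)/\log d+O(\log^3d/(t^2d))$. As $\nabla_yL_v\ge0$ and $I_{\bar v}(v)=0$, the lemma follows.
\end{proof}

The absence of clusters is used only in the next lemma. Let $(\Delta f)(u)=\sum_{v\sim u}(f(u)-f(v))$ be the Laplacian of $G'$. The symmetric matrix $P_s=e^{-s\Delta}$ describes the random walk that crosses each edge at rate $1$. Put $T=d^{-1/10}$ and $h_y=\one_{N_y}$.

\begin{lemma}\label{lem:heat}
For every low vertex $y$, we have $P_Th_y\le1-\eta$ everywhere.
\end{lemma}
\begin{proof}
Let $f=P_Th_y$ and $\zeta=\sqrt\eta$, and suppose that $f(u)>1-\eta$. We have $0\le f\le1$ and $\sum f\le(1+\eta)d$. The spectral theorem gives $\langle f,\Delta f\rangle\le2d/T$ and $\|\Delta f\|_2\le\sqrt{2d}/T=o(d)$. So the average of $f$ over the neighbours of $u$ is at least $1-\eta-o(1)$, and at least $(1-2\zeta)d$ nodes have $f>1-\zeta$. At most $(1+5\zeta)d$ nodes have $f>1-4\zeta$. Thus at most $7\zeta d$ nodes have values in $(1-4\zeta,1-\zeta]$.

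Since $\langle f,\Delta f\rangle\le2d/T$, the function $f$ changes by at least $\zeta$ along only $O(d/T)$ edges. Each node with value in $(1-3\zeta,1-2\zeta]$ lies on at least $d/2$ of these edges, so there are $O(1/T)$ such nodes. It follows that $O(d/T)$ edges leave the set $\{f>1-2\zeta\}$. Remove from this set the $O(1/T)$ nodes with more than $\zeta d$ neighbours outside it. What remains has at most $(1+5\zeta)d$ nodes, induces minimum degree at least $(1-2\zeta)d$, and is left by $O(d^{11/10})$ edges. The corresponding vertices of $G$ form an $\eps$-cluster, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Call a quantity \emph{negligible} if it is $o(S+(1+\lambda)I+n)$. Let $\varphi_y=1-\eta/4$ for high $y$ and $\varphi_y=1$ for low $y$, and put
\[
J=\sum_y\varphi_y\sum_{u\in N_y}I_y(u)\le I.
\]
Define $J^+$ and $J^-$ in the same way, with $c(y,u)$ forced into and out of $W$ respectively. Apply Lemma~\ref{lem:smooth} to $\omega_y=\varphi_yh_y$ with both choices of $\kappa$. As $\hat\omega\le3$, it shows that $J^+-J$ is negligible. So is $J^--J$, because $J=tJ^++(1-t)J^-$ and $t\le1/2$. Therefore
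\[
\sum_e\varphi_e(\alpha_e+\beta_e)\le(1-p+\eta^2)J^++(p+\eta^2)J^-=(1+2\eta^2)J+\text{negligible}.
\]
This suffices if $t<1/\log d$, since then $\lambda\ge1$. For $t\ge1/\log d$ we show that $J\le(1-\eta/4)I+\text{negligible}$, which also suffices. By Lemma~\ref{lem:heat}, it is enough to prove that
\[
\Sigma=\sum_{y\text{ low}}\sum_u(h_y-P_Th_y)(u)\,I_y(u)
\]
is negligible. For the rest of this proof $y$ is low.

Let $F_y=\int_0^TP_sh_y\,ds$, so that $\Delta F_y=h_y-P_Th_y$. Fix one orientation $e=(u,v)$ of each edge of $G'$, and put $b_e(y)=F_y(u)-F_y(v)$. Then
\begin{equation}\label{eq:b}
|b_e(y)|\le T,\qquad\sum_y|b_e(y)|\le6dT,\qquad\sum_eb_e(y)^2=\langle F_y,\Delta F_y\rangle\le\langle F_y,h_y\rangle\le2dT.
\end{equation}
We have $\Sigma=\sum_{e,y}b_e(y)(I_y(u)-I_y(v))$, and
\begin{equation}\label{eq:three}
I_y(u)-I_y(v)=\big(I_y(u)-\E\nabla_yL_e^-\big)+\big(\E\nabla_yL_e^+-I_y(v)\big)-\E\nabla_y\sigma_e.
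\end{equation}

\emph{The first two terms of \eqref{eq:three}.} Let $\omega_y(u)=(\sum_{e\ni u}b_e(y)^2)^{1/2}$ if $\bar u\ne y$, and $\omega_y(u)=0$ otherwise. By \eqref{eq:cond}, the first terms on the arcs leaving $u$ contribute $\E[\nabla_yL_u\sum_eb_e(y)(1-\xi_e^-)]$, where we read $\xi_e^-$ as $0$ if $e$ ends at a copy of $y$. The second terms on the arcs entering $u$ have the same form with $\xi_e^+$. Since $\xi_e^\pm=O(\log d)$, McDiarmid's inequality bounds the total contribution by
\[
O(\log^3d)\sum_{y,u}\omega_y(u)I_y(u).
\]
By \eqref{eq:b}, the numbers $\omega/(T\sqrt{3d})$ satisfy the hypotheses of Lemma~\ref{lem:smooth}, and Cauchy--Schwarz gives $\hat\omega=O(\sqrt T)$. That lemma, with $\kappa=1$, bounds the last display by $(\sqrt T\,I+TS)\log^{O(1)}d$, which is negligible.

\emph{The third term of \eqref{eq:three}.} We have $b_e(y)=\sum_{w\in N_y}\mu_e(w)$, where $\mu_e=\int_0^TP_s(\one_u-\one_v)\,ds$. The walk enters a given node at rate at most $1$ and leaves it at rate at least $d$. Hence $\|P_s\one_u\|_2^2=P_{2s}(u,u)\le e^{-2ds}+1/d$, and $\|\mu_e\|_2=O(T/\sqrt d)$. Gaussian integration by parts gives
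\[
\sum_yb_e(y)\,\E[\psi'(\theta_y)\nabla_y\sigma_e]=\sqrt d\log^2d\cdot\E[\sigma_e\langle\mu_e,g\rangle].
\]
Very likely $\psi'(\theta_y)=1$ and $|\langle\mu_e,g\rangle|\le\|\mu_e\|_2\log d$. As $\sigma_e\ge0$, the third terms contribute $O(T\log^3d)\,S$ in total, which is negligible.
\end{proof}

\subsection{Neighbours see almost the same colours}

By \eqref{eq:budget}, we have $\sum_u\ell_u(t_0)\le\Lambda n$ and $\int R\,dt=O(\Lambda n)$. In particular $D=O(\Lambda n)$. We deduce that $C(u)$ changes little along a typical edge.

\begin{lemma}\label{lem:rigid}
Summing over the arcs of $G'$, we have $\sum_{(u,v)}|C(u)\setminus C(v)|=O(\Lambda d^{3/2}n)$.
\end{lemma}
\begin{proof}
We first find a time at which $I_c(u)\ge1/2$ for most pairs with $c\in C(u)$. Let $t\le1/4$. Solving \eqref{eq:arc} for an arc $e=(u,v)$ of colour $c$ together with its reverse gives
\begin{equation}\label{eq:solve}
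I_c(u)=1+\frac{\ell_v-\ell_u}{1-2t}+r_e,\qquad\text{where }\sum_e|r_e|=O(R+n)
\end{equation}
by Lemma~\ref{lem:key}. Put $x_u=\ell_u-td$. By \eqref{eq:deriv} and \eqref{eq:solve}, we have $x'=-\Delta x/(1-2t)+z$ with $\|z\|_1=O(R+n)$.

The function $\Phi(x)=\sqrt{x^2+d}-\sqrt d$ is convex and nonnegative, with $|\Phi'|\le1$. Therefore
\[
\frac{d}{dt}\sum_u\Phi(x_u)\le-\mathcal E+O(R+n),\qquad\mathcal E=\sum_{uv\in E(G')}(\Phi'(x_u)-\Phi'(x_v))(x_u-x_v).
\]
At time $t_0$ we have $\sum\Phi(x_u)\le\|x\|_1\le2\Lambda n$. So we can fix $t\in[1/8,1/4]$ at which $R$, $\mathcal E$ and $\sum\Phi(x_u)$ are all $O(\Lambda n)$. Then only $O(\Lambda n/\sqrt d)$ nodes have $|x_u|>\sqrt d$. Also $\Phi''\ge1/(3\sqrt d)$ on $[-\sqrt d,\sqrt d]$. Hence all but $O(\Lambda\sqrt d\,n)$ arcs have $|x_u-x_v|\le1/8$ and $|r_e|\le1/4$. For these arcs \eqref{eq:solve} gives $I_c(u)\ge1/2$.

For $c\in C(u)$, let $E_{u,c}$ be the set of arcs $(u,v)$ with $c\notin C(v)$. We must bound $\sum|E_{u,c}|$. The pairs with $I_c(u)<1/2$ or $|E_{u,c}|\le\sqrt d$ contribute $O(\Lambda d^{3/2}n)$. For any other pair, very likely $\sum_{e\in E_{u,c}}\xi_e^-\ge|E_{u,c}|/2$. No arc of $E_{u,c}$ has colour $c$, so \eqref{eq:cond} gives
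\[
|E_{u,c}|/5\le\sum_{e\in E_{u,c}}\E\nabla_cL_e^-=\sum_{e=(u,v)\in E_{u,c}}\big(\E[\xi_e^+\nabla_cL_v]-\E\nabla_c\sigma_e\big).
\]
Now sum over these pairs. As $\xi_e^+=O(1)$ and $c\notin C(v)$, the first terms give $O(dA)$. By \eqref{eq:slack}, the second terms give $O(S\sqrt d\log d)$. Both are $O(\Lambda dn)$.
\end{proof}

\subsection{The first few edges}

The following lemma contradicts \eqref{eq:budget}, and so completes the proof of Proposition~\ref{prop:none}.

\begin{lemma}
We have $\frac1n\sum_u\ell_u(t_0)\ge\Lambda-1+\eta/200-o(1)$.
\end{lemma}
\begin{proof}
By monotonicity we may replace $X$ by a $q$-random set, where $q=\eta/200$. For each node fix $C_0(u)\subseteq C(u)$ of size $d$. Choose $u$ uniformly, and list $W\cap C_0(u)$ in random order as $c_1,\dots,c_N$. Then $N$ is independent of $u$, has mean $\Lambda$, and very likely lies in $[\Lambda/2,2\Lambda]$. Condition on such a value of $N$.

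For a sequence $\mathbf s=(s_1,\dots,s_k)$ of distinct elements of $[N]$, let $x(\mathbf s)$ be the vertex of $G$ reached from $\bar u$ by following the colours $c_{s_1},\dots,c_{s_k}$, if this is possible. We need two facts.

First, for fixed $\mathbf s$ the vertex $x(\mathbf s)$ exists with probability at least $1-d^{-2/5}$. To see this, run a simple random walk $u=u_0,u_1,\dots$ in $G'$. Each step crosses a given arc with probability at most $1/(dn)$. The uniform distributions on $C_0(u)$ and $C(u_i)$ are at total variation distance at most
\[
\frac1d\Big(\deg u_i-d+\sum_{j<i}|C(u_j)\setminus C(u_{j+1})|\Big).
\]
For $i\le N$ this has expectation $O(\Lambda^2/\sqrt d)$, by Lemma~\ref{lem:rigid} and the bound on $D$. Sampling without replacement costs a further $O(\Lambda^2/d)$. So the first $k$ colours of the walk can be coupled to equal $c_{s_1},\dots,c_{s_k}$ with probability $1-O(\Lambda^3/\sqrt d)$.

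Second, if $\mathbf s$ contains an index $i$ that $\mathbf s'$ does not, then $\Prb(x(\mathbf s)=x(\mathbf s'))\le2/d$. Indeed, once $u$ and the other colours are fixed, properness makes $x(\mathbf s)$ an injective function of $c_i$ where it is defined.

Now run the search of Lemma~\ref{lem:cube}. Each queried set comes with an ordering $\mathbf s$, obtained by appending the new element to the ordering of its parent. Declare the set open if $x(\mathbf s)\in X$. Until we meet an undefined or repeated vertex (counting $\bar u$), the answers are independent coin tosses. We may thus couple this search with an ideal one, whose queries are independent of $u,c_1,\dots,c_N$. By the two facts and a union bound, the coupling fails with probability $o(1/\Lambda)$. When it succeeds, an open set of size $k$ certifies that $L_u\ge k$. Hence $\E[L_u\mid N]\ge N-1+q-o(1)$, and we average over $N$.
\end{proof}

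\section{Rainbow Hamilton paths in nearly complete graphs}\label{sec:dense}

\begin{theorem}\label{thm:dense}
Let $1/N\ll\eps\ll\gamma\ll\beta\ll1$. Let $H$ be a properly edge-coloured graph on $N$ vertices with $\delta(H)\ge(1-\eps)N$, and suppose that one of the following holds.
\begin{itemize}
\item[(a)] There are exactly $N$ colours, and each has at least $(1-\eps)N/2$ edges.
\item[(b)] At most $(1-\beta)N$ colours have at least $(1-\gamma)N/2$ edges.
\end{itemize}
Then every vertex $v_0$ is an end of a rainbow Hamilton path.
\end{theorem}

Part (a) does not involve $\beta$ or $\gamma$, so it holds for an absolute constant $\eps$. Closely related results are derived in \cite{BMMP} from the technical theorems of \cite{M23}. We give a direct proof of the form we need. It uses three ideas of Montgomery \cite{M19,M23}: finding interchangeable objects in expanding pieces of an auxiliary graph, combining them through Lemma~\ref{lem:template}, and using up leftover colours one at a time.

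We will often use the fact that any two vertices of $H$ are joined by a path of length two avoiding any given $N/10$ other vertices and $N/10$ colours.

\subsection{Path forests with few components}

\begin{lemma}\label{lem:forest}
Obtain $H'$ from $H$ by deleting $o(N)$ vertices and some colours, in such a way that each remaining vertex loses $o(N)$ edges. In case (a), suppose that equally many vertices and colours are deleted. Then $H'$ has a spanning rainbow path forest with $O(N^{4/5})$ components.
\end{lemma}
\begin{proof}
Let $N'=|V(H')|$. We first find edge weights in $[0,4/N']$ that sum to $2$ at each vertex and to at most $1$ on each colour. In case (a) set $\gamma=\eps$. Let $P$ be the set of colours of $H'$ with at least $(1-\gamma)N/2$ edges in $H$, and let $\tau_vN'$ be the number of edges of $H'$ at $v$ with colours in $P$.

For $x\in\mathbb R^{V(H')}$ with mean $\bar x$, define $w_x(uv)$ to be $(x_u+x_v)/N'$, minus the average of this expression over the colour class of $uv$ if that colour is in $P$. The total weight at $v$ is
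\[
(\mathsf Tx)_v=x_v+(1-2\tau_v)\bar x+O(\gamma)\|x\|_\infty .
\]

In case (a), start by spreading weight $1$ evenly over each colour. The vertex sums are $2+O(\eps)$, and their mean is exactly $2$. The operator $\mathsf T$ preserves the subspace $\bar x=0$, on which it is within $O(\eps)$ of the identity. So adding a suitable $w_x$ with $\|x\|_\infty=O(\eps)$ corrects the vertex sums and leaves the colour sums unchanged.

In case (b), start with weight $2/N'$ on each edge. The mean $\bar\tau$ is at most $1-\beta/2$. The map $x\mapsto x+(1-2\tau)\bar x$ multiplies means by $2(1-\bar\tau)\ge\beta$, so its inverse has $\ell_\infty$-norm $O(1/\beta)$. As $\gamma\ll\beta$, the same holds for $\mathsf T$. We can therefore correct the vertex sums with $\|x\|_\infty=O(\eps/\beta)$. The sums on colours in $P$ do not change, and the others are at most $(1-\gamma)(1+O(\eps/\beta))\le1$.

Let $w$ be the resulting weights, and put $s=\lceil N^{1/5}\rceil$ and $\Delta_0=N'/(2s)$. Assign each vertex to one of $s$ layers at random. Keep each edge $e$ between consecutive layers with probability $w(e)N'/4$. For each kept edge $uv$ of colour $c$, with $u$ in the lower layer, form the triple $\{u^+,v^-,c\}$. These triples form a linear hypergraph.

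Each degree is a sum of independent indicators with mean at most $\Delta_0$, once we fix the layer of $u$ in the case of $u^\pm$. The expected number of triples is $(1-1/s)\Delta_0N'$. By Chernoff's inequality, some outcome has maximum degree at most $\Delta_0+N^{0.45}$ and at least $(1-1/s)\Delta_0N'-1$ triples. Theorem~\ref{thm:MR} gives a matching of size $N'-O(N^{4/5})$. The corresponding edges form a rainbow path forest.
\end{proof}

For the rest of this section, put $\rho=N^{-1/100}$.

\begin{proof}[Proof of Theorem~\ref{thm:dense}(b)]
Let $C_0$ be a $\rho$-random set of colours. For vertices $x,y$, possibly equal, call an arc $(x',y')$ a \emph{slot} for $(x,y)$ if its colour is not in $C_0$, and $xx'$ and $yy'$ are edges with distinct colours in $C_0$. Each colour affects $O(N)$ of the candidate arcs. By concentration, we can fix $C_0$ so that every pair has at least $\rho^2N^2/3$ slots and every vertex sees at most $2\rho N$ colours of $C_0$.

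Sample each arc with colour outside $C_0$ with probability $\rho^3/N$. The expected number of pairs of sampled arcs sharing a vertex or colour is $O(\rho^6N)$. After discarding such pairs and any arc at $v_0$, some outcome gives a rainbow matching of size $o(N)$ that contains at least $\rho^5N/5$ slots for every pair. Join $v_0$ and this matching into a rainbow path $Q$ from $v_0$, using paths of length two that avoid $C_0$.

Apply Lemma~\ref{lem:forest} after deleting $V(Q)$, $C(Q)$ and $C_0$. Insert each component of the forest into $Q$ in place of a slot for its pair of ends. Each insertion rules out at most five slots for any other pair. As $N^{4/5}=o(\rho^5N)$, all components can be inserted.
\end{proof}

\subsection{A connecting lemma}

Assume (a) from now on, and call the vertices and colours of $H$ \emph{resources}. We consider bipartite graphs $\Gamma$ of the following kind.
\begin{itemize}
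\item Each vertex $v$ has a capacity $\operatorname{cap}(v)\ge\max\{\deg v,N\}$, and the capacities on each side add up to the same number $M\le N^4$.
\item Each vertex carries between one and three resources. Each edge carries the resources of its ends and two \emph{extra} resources, and these are all distinct.
\item If $v$ does not carry the resource $r$, then $O(\operatorname{cap}(v)/N)$ edges at $v$ carry $r$.
\end{itemize}
A subgraph of $\Gamma$ is \emph{clean} if the resources of its vertices and the extra resources of its edges are all distinct.

\begin{lemma}\label{lem:connect}
Fix $\delta>0$ and suppose that $e(\Gamma)\ge(1-\delta)M$. Then $\Gamma$ has a subgraph $\Gamma'$ with at least $(1-3\delta)M$ edges and the following property. Let $u,v$ lie in the same component of $\Gamma'$ and share no resource, and let $Z$ be a set of at most $N/\log^8N$ other resources. Then $\Gamma'$ contains a clean $u$--$v$ path of length $O(\log^6N)$ that avoids $Z$.
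\end{lemma}
\begin{proof}
Apply the following two operations for as long as possible. If a component $K$ has a nonempty subset $B$ with $\operatorname{cap}(B)\le\operatorname{cap}(K)/2$ that is left by fewer than $\operatorname{cap}(B)/\log^2N$ edges, delete those edges. If $0<\deg v<\operatorname{cap}(v)/10$, delete the edges at $v$.

Each vertex lies in $O(\log N)$ of the sets $B$, so the first operation deletes $o(M)$ edges. Suppose the second deletes $m_0$ edges. Whenever it is applied, the capacity already unused at $v$ is at least nine times the number of edges deleted. Thus $9m_0\le2(\delta M+o(M)+m_0)$, and the final graph $\Gamma'$ has enough edges.

Every nontrivial component of $\Gamma'$ has conductance at least $1/\log^2N$. By Cheeger's inequality \cite{LP}, the second eigenvalue of its simple random walk is at most $1-1/(2\log^4N)$. The spectrum is symmetric, since the graph is bipartite. So after at least $m=\lceil\log^6N\rceil$ steps, the walk is at any given vertex $x$ of the appropriate side with probability $(2+o(1))\pi(x)$, where $\pi$ is the stationary distribution.

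Take a random walk from $u$ of length $10m$ or $10m+1$, according to parity, conditioned to end at $v$. List the resources of its interior vertices and the extra resources of its edges. For any two positions in this list, the walk has a run of $m$ consecutive edges that involves neither. By reversibility and the mixing estimate, the parts before and after this run are distributed, up to a factor $1+o(1)$, as independent unconditioned walks from $u$ and from $v$.

A step of an unconditioned walk introduces distinct resources, and introduces any given resource with probability $O(1/N)$. Hence two given positions agree with probability $O(1/N)$. Likewise, a given position holds a resource of $Z$, $u$ or $v$ with probability $O((|Z|+1)/N)$. The list has length $O(m)$, so a union bound completes the proof.
\end{proof}

\subsection{The case of exactly $N$ colours}

\begin{proof}[Proof of Theorem~\ref{thm:dense}(a)]
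We build a path that can give up short subpaths and pairs of colours on demand. We then use these to cover whatever Lemma~\ref{lem:forest} leaves behind.

\textbf{Two auxiliary graphs.} The sides of $\Gamma_1$ are the ordered pairs of vertices, with capacity $N^2$, and the ordered triples of colours, with capacity $N$. For each rainbow path $xx'y'y$ with colours $a,z,b$, join $(x,y)$ to $(a,z,b)$ by an edge with extra resources $x',y'$. By properness, Lemma~\ref{lem:connect} applies with $\delta=4\eps$. So some triple has at least $(1-12\eps)N$ neighbours in $\Gamma_1'$. Let $\mathcal Q$ be this set of pairs. Its members lie in one component of $\Gamma_1'$, and they have distinct first entries and distinct second entries.

The sides of $\Gamma_2$ are the ordered pairs of vertices and the ordered pairs of colours, all with capacity $N$. Join $(x,y)$ to $(a,b)$ if $a\ne b$ and there is $(x',y')\in\mathcal Q$ such that $x,y,x',y'$ are distinct, $xx'$ has colour $a$, and $yy'$ has colour $b$. The extra resources of this edge are $x',y'$. Lemma~\ref{lem:connect} applies with $\delta=15\eps$. So some edge of $\Gamma_2'$ has both ends of degree $(1-O(\sqrt\eps))N$. Let $K$ be the component containing it. The neighbourhoods of its two ends have the form
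\[
\{(x,\tau x):x\in V^*\}\qquad\text{and}\qquad\{(a,a^*):a\in C^*\},
\]
where $x\mapsto\tau x$ and $a\mapsto a^*$ are injective and $|V^*|,|C^*|\ge(1-O(\sqrt\eps))N$.

\textbf{Steps and links.} Say that $x,x'\in V^*$ \emph{clash} if $\{x,\tau x\}$ meets $\{x',\tau x'\}$, and define clashes in $C^*$ in the same way. Each element clashes with at most three elements. Remove from $V^*$ the at most two elements $x$ with $v_0\in\{x,\tau x\}$.

For a colour $c$, let $f_c(x)$ be the neighbour of $\tau x$ in colour $c$, if it exists and lies in $V^*$. This is an injection defined on $(1-O(\sqrt\eps))N$ vertices. Call $c$ \emph{exceptional} if $f_c(x)$ clashes with $x$ for more than $N/100$ values of $x$. For a colour $r$, call $c$ \emph{$r$-exceptional} if the same is true of $f_r(f_c(x))$. For fixed $x$, both expressions are injective in $c$. So there are at most $300$ exceptional colours, and at most $300$ $r$-exceptional colours for each $r$. Remove from $C^*$ every $a$ for which $a$ or $a^*$ is exceptional.

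We will later join $x$ to $\tau x$ by a short path $F_x$. To \emph{visit} $x$ will mean to enter $F_x$ at $x$ and leave it at $\tau x$. A \emph{step} from a vertex $v$ is determined by a colour $a\in C^*$ that joins $v$ to some $x\in V^*$. It has one of three types:
\begin{enumerate}
\item visit $x$, using the colour $a$;
\item visit $x$ and $f_q(x)$, using $a$ and a prescribed colour $q$;
\item visit $x$, $f_q(x)$ and $f_r(f_q(x))$, using $a$ and prescribed colours $q,r$.
\end{enumerate}
We require that $q$ and $r$ are not exceptional, and that $q$ is not $r$-exceptional. Then there are at least $N/2$ choices of $a$ for which the visited elements exist and no two of them clash.

A \emph{link} from $v$ to $v'$ visits two elements $x_1,x_2\in V^*$ that do not clash. It uses edges $vx_1$, $(\tau x_1)x_2$ and $(\tau x_2)v'$, whose colours must lie in $C^*$ and must not clash. There are at least $N^2/2$ links from $v$ to $v'$. Once the prescribed data are fixed, each element of $V^*\cup C^*$ is chosen in $O(1)$ of the steps and in $O(N)$ of the links.

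Mark each element of $V^*\cup C^*$ with probability $\rho$. Let $\mathcal P\subseteq V^*$ and $\mathcal A\subseteq C^*$ consist of the marked elements that clash with no other marked element. By McDiarmid's inequality, we can fix an outcome in which both sets have size between $\rho N/2$ and $2\rho N$ and, for all prescribed data,
\begin{equation}\label{eq:options}
\text{at least $\rho^4N/4$ steps and at least $\rho^5N^2/4$ links choose only elements of $\mathcal P\cup\mathcal A$.}
\end{equation}

\textbf{The absorber.} Put $s=\lceil N^{0.9}\rceil$.

\begin{claim}
There are a vertex set $V_A$ and a colour set $C_A$, both of size $o(N)$, a vertex $v_1$, and paths $F_x$ of length two from $x$ to $\tau x$ for $x\in\mathcal P$, with the following properties. The set $C_A$ contains all exceptional colours. The paths $F_x$ and the pairs $\{a,a^*\}$ with $a\in\mathcal A$ use distinct resources, all from $V_A\cup C_A$. After removing the resources of any $2s-1$ of these paths and any $s$ of these pairs, there is a rainbow $v_0$--$v_1$ path that uses exactly the remaining resources of $V_A\cup C_A$.
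\end{claim}
\begin{proof}
Each choice below uses new resources other than $v_0$. This is possible because only $O(\rho N\log^{12}N)$ resources are used in total.

Take the graph of Lemma~\ref{lem:template} with $m=|\mathcal P|-(2s-1)$, and keep only $|\mathcal P|$ vertices of $Z$. Identify them with the pairs $(x,\tau x)$ for $x\in\mathcal P$. Map $Y$ to further vertex pairs of $K$, and map $X$ to colour pairs of $K$. Treat a second graph, with $m=|\mathcal A|-s$, in the same way with the sides exchanged, so that its set $Z$ becomes $\{(a,a^*):a\in\mathcal A\}$. Using Lemma~\ref{lem:connect}, replace every edge of both graphs by a path in $K$. This gives a clean subgraph $B$ of $K$. The paths have odd length, so after any removal allowed in the claim, the rest of $B$ has a perfect matching $\mathcal M$.

Call a vertex of $B$ an \emph{anchor} if it lies on the same side of $\Gamma_2$ as the set $X$ of its own graph. Every edge of $B$ has exactly one anchor, and anchors are never removed. Call the extra pair $(x',y')\in\mathcal Q$ of an edge of $B$ its \emph{gap}. For each anchor, use Lemma~\ref{lem:connect} to join the gaps of its edges, one after another, into a single path of $\Gamma_1'$. Let $B'$ be the union of these paths, and call all its vertex pairs gaps. Each of the paths begins and ends with a gap, and contains the gap of exactly one edge of $\mathcal M$. After deleting those gaps, the rest of $B'$ therefore has a perfect matching $\mathcal M'$.

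We now lay out a structure in $H$ that does not depend on $\mathcal M$. Join the two entries of each vertex pair of $B$ by a path of length two; these paths include the $F_x$. Each gap $(x,y)$ lies on $j\le2$ edges of $B'$, with extra pairs $(x_i,y_i)$ for $1\le i\le j$. Form its \emph{block}, which for $j=2$ is the sequence
\[
x,\quad y\leadsto x_1y_1\leadsto x_2y_2,
\]
and which is truncated accordingly for smaller $j$. Here $\leadsto$ denotes a new path of length two, each $x_iy_i$ is an edge, and $x$ is not yet joined to $y$. Using further paths of length two, string together $v_0$, all the blocks, and one edge of each exceptional colour not used so far. Let $v_1$ be the last vertex, and let $V_A\cup C_A$ be the set of all resources used.

Given $\mathcal M$ and $\mathcal M'$, we close the gaps as follows. If a gap belongs to an edge of $\mathcal M$ with colour pair $(a,b)$, insert into it the path joining that edge's vertex pair, using the colours $a$ and $b$. Any other gap $(x,y)$ lies on an edge of $\mathcal M'$, with extra pair $(x_i,y_i)$ say. Replace $x_iy_i$ by $xx_i$ and $yy_i$, which reverses the segment from $y$ to $x_i$. In both cases the block becomes a path with the same ends.

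Every pair of $B$ that was not removed is now used exactly once. Each triple $(a,z,b)$ of $B'$ lies on two edges of $B'$. The one in $\mathcal M'$ contributes the colours $a$ and $b$, and the other contributes $z$. So we obtain the required path.
\end{proof}

\textbf{Finishing the path.} Counting the edges of the path in the claim gives
\[
|V_A|-3(2s-1)-1=|C_A|-2(2s-1)-2s,
\]
so $|V_A|=|C_A|$. Delete $V_A$ and $C_A$ and apply Lemma~\ref{lem:forest}. The resulting forest has $h=O(N^{4/5})$ components and misses exactly $h$ of the remaining colours.

Starting at $v_1$, join the components one after another by $h$ links. These use $2h$ elements of $\mathcal P$ and $3h$ elements $a\in\mathcal A$. Call the $3h$ corresponding colours $a^*$ and the $h$ missed colours \emph{spare}. No spare colour is exceptional.

Continue with one step of type 1, then $4h$ steps of type 3, and then $s-7h-1$ steps of type 2. In each step after the first, let $q$ be the colour $a^*$ from the previous step. In the steps of type 3, let $r$ run through the spare colours. When the next step has type 3, choose $a$ so that $a^*$ is not $r$-exceptional for the next value of $r$. The elements already used rule out only $O(s)$ steps and $O(sN)$ links. So by \eqref{eq:options} we can always choose unused elements of $\mathcal P\cup\mathcal A$.

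In total we use $s$ elements of $\mathcal A$, and $2h+1+12h+2(s-7h-1)=2s-1$ elements of $\mathcal P$. The claim supplies a $v_0$--$v_1$ path on the rest of $V_A\cup C_A$, which completes a rainbow Hamilton path.
\end{proof}

\section{Long rainbow paths in graphs with a cluster}\label{sec:cluster}

We now prove Proposition~\ref{prop:cluster}. Let $1/d\ll\eps\ll\gamma\ll\beta\ll1$, and let $U$ be an $\eps$-cluster in a $d$-reduced graph $G$. Put $H=G[U]$ and $n=|U|$. Let $P$ be the set of colours with at least $(1-2\gamma)n/2$ edges in $H$, and call an edge of $G$ \emph{rare} if its colour is not in $P$. We distinguish two cases.

\emph{Case I: $|P|\le(1-2\beta)d$.} Put $m=0$.

\emph{Case II: $|P|>(1-2\beta)d$.} Put $m=\max\{0,d-|P|\}\le2\beta d$. Call a vertex of $U$ \emph{weak} if it has fewer than $(1-\sqrt\beta)n$ edges in $H$ with colours in $P$. There are at least $(1-3\beta)n^2/2$ such edges in total, so at most $3\sqrt\beta n$ vertices are weak. In Case I we call no vertex weak.

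In both cases every vertex of $G$ lies on at least $m$ rare edges. Put $k=\max\{0,d-n\}\le d^{1/5}$. Before applying Theorem~\ref{thm:dense}, we have to collect the $m$ colours and $k$ vertices that the cluster lacks.

\begin{lemma}\label{lem:collect}
There is a rainbow path forest in $G$ on $O(m+d^{1/5})$ vertices that has at least $m$ rare edges, at least $k$ vertices outside $U$, and at most one end outside $U$.
\end{lemma}
\begin{proof}
At least half of the vertices of $H$ lie on at least $m-d^{1/5}$ rare edges of $H$. By Lemma~\ref{lem:matching}, $H$ contains a rainbow matching $M$ of $\max\{0,m-\lceil d^{1/5}\rceil\}$ rare edges. We collect the remaining ones along a short route that may leave $U$. The danger is that a single move could block two rare edges later on, one through its colour and one through the vertex it leaves. When this may happen, we postpone the choice of the colour.

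Call a vertex outside $U$ \emph{popular} if it sends at least $\sqrt d$ edges to $U\setminus V(M)$ with colours outside $C(M)$. If there are at least $k$ popular vertices, put $Z=V(M)$. Otherwise, let $Z$ consist of $V(M)$ and the popular vertices. Choose a vertex $u\in U\setminus V(M)$ of degree $d$ that is not weak. This is possible because two of the non-weak vertices of $U\setminus V(M)$ are adjacent and $G$ is $d$-reduced. In Case II, $u$ lies on at most $d/10$ rare edges.

The route starts at $u$ and moves by edges and by jumps. A \emph{jump} from $x$ to an unvisited vertex $w\notin Z$ is possible if there are at least $\sqrt d$ paths $xyw$ in which $xy$ is rare, $y\notin V(M)$, and neither colour is in $C(M)$. We maintain a matching $M'\subseteq M$, initially equal to $M$. It shares no colour with the route, and meets it at most in its current end. An edge is \emph{fresh} if it leads to an unvisited vertex and its colour is neither on the route nor on $M'$. The \emph{score} is
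\[
|M'|+\#\{\text{jumps}\}+\#\{\text{rare edges on the route}\}.
\]

\emph{Opening phase.} This phase is run only if there are fewer than $k$ popular vertices. In that case $u$ has at least $k+1$ neighbours outside $U$, and we move to one that is not popular. If the colour of this edge is on $M'$, delete the corresponding edge from $M'$. Then make $k-1$ further moves to vertices outside $U\cup Z$, by a jump whenever one is possible and by a fresh edge otherwise. A suitable fresh edge exists, since a non-popular vertex outside $U$ has fewer than $\sqrt d+3|M|$ neighbours in $U$.

\emph{Main phase.} While the score is less than $m$, apply the first available rule at the current end $x$.
\begin{enumerate}
\item Make a jump. If $x$ lies on an edge of $M'$, delete that edge from $M'$.
\item Move along an edge of $M'$, and delete it from $M'$.
\item Move along a fresh rare edge.
\item Move along a fresh edge to a vertex $y\notin Z$. If $x\notin Z$, choose $y$ so that it has a fresh rare edge of its own.
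\end{enumerate}
The score never decreases. From a vertex outside $Z$ it increases within two moves. From a vertex of $Z$, within two moves either the score increases or we leave $Z$. So the route makes $O(d^{1/5})$ moves in total.

We must check that rule 4 is available when the others are not. This is clear if $x\in Z$, so let $x\notin Z$. Let $Y$ be the set of unvisited neighbours $y\notin Z$ of $x$ for which the colour of $xy$ is neither on the route nor on $M$. If $x\in U$, keep only those in $U$. Then $|Y|\ge d/2$.

As the score is less than $m$, each $y\in Y$ has a rare edge $yz$ whose colour is neither on the route nor on $M'$, and for which $z$ is not the start of a jump. We have $z\ne x$, since rule 3 is unavailable. If some such $z$ is unvisited, we are done. So fix a visited vertex $z\ne x$ that is not the start of a jump, and count the vertices $y$ that could have chosen it. Only $O(d^{1/5})$ of them use a colour of $M\setminus M'$. For the rest there are three possibilities.
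\begin{itemize}
\item The vertex $z$ was left in the main phase, or $z\ne u$ was left in the opening phase and $x\notin U$. Then a jump from $z$ to $x$ was impossible, so there are fewer than $\sqrt d$ such $y$.
\item The vertex $z\ne u$ was left in the opening phase and $x\in U$. Then $z$ is not popular and $Y\subseteq U\setminus V(M)$, so again there are fewer than $\sqrt d$.
\item We have $z=u$. The main phase only runs in Case II, so there are at most $d/10$.
\end{itemize}
The total over all $z$ is at most $d/10+O(d^{7/10})<|Y|$, as required.

Finally, replace each jump by one of its paths, using a new middle vertex and new colours. There are at least $\sqrt d$ options, and only $O(d^{1/5})$ are excluded. The route and $M'$ now form a rainbow path forest with at least $m$ rare edges and at most one end outside $U$. If the opening phase was run, the forest has $k$ vertices outside $U$. Otherwise choose $k$ popular vertices. For each one not yet in the forest, add a path of length two centred at it, with new colours and new ends in $U$.
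\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
Using paths of length two in $H$, join the forest from Lemma~\ref{lem:collect} and all remaining weak vertices into a single rainbow path $Q$ that ends at a non-weak vertex $v_0\in U$. Its length is $O(d^{1/5})$ in Case I and $O(\sqrt\beta\,d)$ in Case II. Put $N=d-e(Q)$ and $U'=(U\setminus V(Q))\cup\{v_0\}$. Then $|U'|\ge n+k-e(Q)\ge N$. It remains to find a rainbow path from $v_0$ on at least $N$ vertices of $U'$ that avoids $C(Q)$.

In Case I, consider $H[U']$ without the colours of $Q$. Its minimum degree is at least $(1-3\eps)|U'|$. Every colour with at least $(1-\gamma)|U'|/2$ edges lies in $P$, and $|P|\le(1-\beta)|U'|$. So Theorem~\ref{thm:dense}(b) applies.

In Case II, at least $|P|-(e(Q)-m)\ge N$ colours of $P$ do not appear on $Q$. Keep $N$ of these colours and $N$ vertices of $U'$, including $v_0$. As $|P|\le n/(1-2\gamma)$, we have discarded only $O(\sqrt\beta\,d)$ colours of $P$ and $O(\sqrt\beta\,d)$ vertices of $U$. No weak vertex remains. Hence every degree is at least $(1-O(\sqrt\beta))N$, and every colour has at least $(1-O(\sqrt\beta))N/2$ edges. So Theorem~\ref{thm:dense}(a) applies.
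\end{proof}

\section{Concluding remarks}\label{sec:conc}

\textbf{Small degrees.} The constant $d_0$ given by our proof is very large, and we do not settle Conjecture~\ref{conj} below it.

\textbf{Average degree.} An $n$-vertex graph with more than $kn$ edges has a subgraph of minimum degree at least $k+1$. For large $k$, Theorem~\ref{thm:main} therefore bounds the rainbow Tur\'an number of the $k$-edge path by $kn$, compared with $(9k/7+2)n$ in \cite{EGM}. The example in the introduction gives a lower bound of $kn/2$ for infinitely many $n$.

\begin{problem}
For large $k$, does every properly edge-coloured graph with average degree greater than $k$ contain a rainbow path of length $k$?
\end{problem}

The identity \eqref{eq:arc} holds in any properly edge-coloured graph. However, we used the minimum degree to afford the reduced weights at high vertices in \eqref{eq:weights}, and again to collect the missing colours in Lemma~\ref{lem:collect}.

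\textbf{Improper colourings.} The full conjecture of Chen and Li \cite{CL} assumes only that each vertex sees at least $d$ colours. Our method does not reach it. When we sum \eqref{eq:arc}, we need each colour to be counted at most once at each node, and this fails for improper colourings.

\begin{thebibliography}{99}
\bibitem{APS} N. Alon, A. Pokrovskiy and B. Sudakov, Random subgraphs of properly edge-coloured complete graphs and long rainbow cycles, \emph{Israel J. Math.} 222 (2017), 317--331.
\bibitem{And} L. D. Andersen, Hamilton circuits with many colours in properly edge-coloured complete graphs, \emph{Math. Scand.} 64 (1989), 5--14.
\bibitem{BCR} J. Babu, L. S. Chandran and D. Rajendraprasad, Heterochromatic paths in edge colored graphs without small cycles and heterochromatic-triangle-free graphs, \emph{European J. Combin.} 48 (2015), 110--126.
\bibitem{BBKMM} B. Bedert, M. Buci\'c, N. Kravitz, R. Montgomery and A. M\"uyesser, On Graham's rearrangement conjecture over $\mathbb F_2^n$, arXiv:2508.18254.
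\bibitem{BMMP} C. Bowtell, R. Montgomery, A. M\"uyesser and A. Pokrovskiy, A proof of Andersen's rainbow path conjecture for large $n$, arXiv:2608.06369.
\bibitem{BFMPY} M. Buci\'c, B. Frederickson, A. M\"uyesser, A. Pokrovskiy and L. Yepremyan, Towards Graham's rearrangement conjecture via rainbow paths, arXiv:2503.01825.
\bibitem{CL} H. Chen and X. Li, Long heterochromatic paths in edge-colored graphs, \emph{Electron. J. Combin.} 12 (2005), R33.
\bibitem{DFL} J. Diemunsch, M. Ferrara, A. Lo, C. Moffatt, F. Pfender and P. S. Wenger, Rainbow matchings of size $\delta(G)$ in properly edge-colored graphs, \emph{Electron. J. Combin.} 19 (2012).
\bibitem{EGM} B. Ergemlidze, E. Gy\H ori and A. Methuku, On the rainbow Tur\'an number of paths, \emph{Electron. J. Combin.} 26 (2019).
\bibitem{FP} J. A. Fill and R. Pemantle, Percolation, first-passage percolation and covering times for Richardson's model on the $n$-cube, \emph{Ann. Appl. Probab.} 3 (1993), 593--629.
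\bibitem{Gra} R. L. Graham, On sums of integers taken from a fixed sequence, \emph{Proc. Washington State Univ. Conf. on Number Theory} (1971), 22--40.
\bibitem{GK} R. L. Graham and D. J. Kleitman, Increasing paths in edge ordered graphs, \emph{Period. Math. Hungar.} 3 (1973), 141--148.
\bibitem{JPS} D. Johnston, C. Palmer and A. Sarkar, Rainbow Tur\'an problems for paths and forests of stars, \emph{Electron. J. Combin.} 24 (2017).
\bibitem{KW} P. Kuang and Y. Wang, Graham's rearrangement conjecture in finite groups, arXiv:2612.02209.
\bibitem{LP} D. A. Levin and Y. Peres, \emph{Markov Chains and Mixing Times}, 2nd ed., Amer. Math. Soc., 2017.
\bibitem{MM} M. Maamoun and H. Meyniel, On a problem of G. Hahn about coloured Hamiltonian paths in $K_{2t}$, \emph{Discrete Math.} 51 (1984), 213--214.
\bibitem{MR} M. Molloy and B. Reed, Near-optimal list colorings, \emph{Random Structures Algorithms} 17 (2000), 376--402.
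\bibitem{M19} R. Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019), 106793.
\bibitem{M23} R. Montgomery, A proof of the Ryser--Brualdi--Stein conjecture for large even $n$, arXiv:2310.19779.
\bibitem{PS} H. T. Pham and L. Sauermann, On Graham's rearrangement conjecture, arXiv:2602.15797.
\bibitem{RS} O. Riordan and A. Scott, A short proof of the Erd\H os--S\'os conjecture, arXiv:2609.15893.
\bibitem{Sch} A. Schrijver, Rainbow paths in edge-coloured regular graphs, manuscript.
\bibitem{Wil} C. Wilson, Rainbow paths in directed graphs, arXiv:2609.06706.
\bibitem{Wood} D. R. Wood, The Erd\H os--S\'os theorem, arXiv:2609.17877.
\end{thebibliography}

\end{document}
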